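\documentclass[10pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{intro}{Theorem}
\renewcommand{\theintro}{\Alph{intro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\Kern}{\mathrm{Ker}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\at}{\mathrm{at}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\Art}{\mathsf{Art}}
\newcommand{\xxx}{\mathcal{X}}
\newcommand{\hhh}{\mathcal{H}}
\newcommand{\ooo}{\mathcal{O}}
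\newcommand{\mmm}{\mathfrak{m}}
\newcommand{\nnn}{\mathfrak{n}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\ctr}{\mathbin{\lrcorner}}

\title[Semiregularity in positive and mixed characteristic]{Semiregularity and the lifting of complexes in positive and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the semiregularity theorem of Bloch and Buchweitz--Flenner over
complete regular local rings of positive and mixed characteristic, with no
bound on the ramification or on the dimension. The closed fibre is assumed to
satisfy the Mazur--Ogus condition, and in mixed characteristic the prime is
odd. A semiregular perfect complex extends over a smooth projective family if
and only if its crystalline Chern classes stay of Hodge type. This proves the
$p$-adic variational Hodge conjecture for semiregular complexes, as well as an
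integral form of the variational Tate conjecture for them. For arbitrary
complexes we bound the dimension of the miniversal deformation from below.
\end{abstract}
\maketitle

\section{Introduction}

The obstruction against lifting a complex $E_0$ along a small deformation of
the ambient category lies in $\Ext^2(E_0,E_0)$. This was shown by Lowen
\cite{Lowen} for flat deformations of abelian categories over quite general
commutative rings; see also \cite{Lieblich,HT} for schemes. It settles the
lifting problem for exceptional objects. For most other objects of geometric
interest the group $\Ext^2$ is nonzero, and one has to decide whether the
obstruction \emph{class} vanishes.

In characteristic zero the main tool for this is semiregularity. Bloch
\cite{Bloch} for subschemes, and Buchweitz and Flenner \cite{BF} for
complexes, mapped the obstruction group to Hodge cohomology. They showed that
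the image of the obstruction is the failure of a cycle class to stay in the
Hodge filtration. The variational Hodge conjecture follows whenever the map is
injective. In the current paper we prove such a theorem in characteristic $p$
and in mixed characteristic.

Let us first recall what is at stake there. The $p$-adic variational Hodge
conjecture of Fontaine and Messing \cite[Conjecture 1.2]{BEK} predicts that a
rational $K$-theory class on the special fibre of a smooth projective scheme
over the Witt vectors has the same Chern character as a class on the whole
scheme, as soon as this Chern character lies in the Hodge filtration. Morrow's
variational Tate conjecture \cite{Morrow} is the counterpart in equal
characteristic. Infinitesimal versions are known
\cite{BEK,AMMN,Morrow}. They produce compatible $K$-theory classes on all
thickenings of the special fibre, but there is no known way to algebraize
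these. A compatible system of \emph{complexes}, on the other hand, is always
algebraizable.

Throughout, $k$ is an algebraically closed field of characteristic $p$, with
Witt ring $W$ and $K=W[1/p]$. We fix a complete regular local ring $\Lambda$
with residue field $k$, and we assume
\begin{equation}\label{prime}
p>2\qquad\text{or}\qquad p\Lambda=0.
\end{equation}
Consider a smooth projective $\Lambda$-scheme $\xxx$ whose closed fibre $X_0$
satisfies the \emph{Mazur--Ogus condition}
\begin{equation}\label{MO}
\sum_{a+b=j}\dim_k H^b(X_0,\Omega^a)=b_j:=\dim_K H^j_{\crys}(X_0/W)\otimes K
\qquad\text{for all }j.
\end{equation}
This says that crystalline cohomology is torsion free and that the Hodge--de
Rham spectral sequence degenerates. It holds for abelian varieties, K3
surfaces and smooth complete intersections, for their products, and for the
reductions of any given variety of characteristic zero at almost all primes.

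For a perfect complex $E_0$ on $X_0$ with Atiyah class $\at(E_0)$, put
$$\sigma_i:\Ext^2_{X_0}(E_0,E_0)\lra H^{i+1}(X_0,\Omega^{i-1}):
u\longmapsto \tr(u\circ\at(E_0)^{i-1})\qquad(i\geq 1).$$
These are the maps of \cite{BF} without their denominators. We call $E_0$
\emph{semiregular} if $(\sigma_i)_{i\geq 1}$ is injective. We say that the
Chern class $c_i(E_0)$ \emph{stays of Hodge type over $\Lambda$} if it extends
to a section of the relative crystalline cohomology of $\xxx$ whose de Rham
realization lies in $F^i$ (Definition \ref{defhodge}). Our main result is the
following.

\begin{intro}\label{A}
For a semiregular complex $E_0$, the following are equivalent.
\begin{enumerate}
\item All Chern classes of $E_0$ stay of Hodge type over $\Lambda$.
\item $E_0$ is the derived restriction of a perfect complex on $\xxx$.
\item The base of the miniversal deformation of $E_0$ over $\xxx$ is a power
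series ring over $\Lambda$.
\end{enumerate}
\end{intro}

For the three basic choices of $\Lambda$, condition (1) takes a familiar form.

\begin{intro}\label{B}
Let $E_0$ be semiregular.
\begin{enumerate}
\item \emph{($\Lambda=k$)} The deformations of $E_0$ on $X_0$ are
unobstructed.
\item \emph{($\Lambda=W$, $p>2$)} The complex $E_0$ lifts to $\xxx$ if and
only if $\mathrm{ch}_i(E_0)$ lies in $F^iH^{2i}_{\dR}(\xxx_K/K)$ for all $i$.
\item \emph{($\Lambda=k[[t]]$)} The complex $E_0$ extends to $\xxx$ if and
only if every $c_i(E_0)$ extends to a horizontal element of
$H^{2i}_{\crys}(\xxx/W[[t]])$.
\end{enumerate}
\end{intro}

Part (2) is the conjecture of Fontaine and Messing for the classes of
semiregular complexes. Part (1) does not require $X_0$ to lift to
characteristic zero. Theorem \ref{A} is the extreme case of a result on
arbitrary complexes, which is contained in Theorem \ref{general} below.

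\begin{intro}\label{C}
Let $E_0$ be any perfect complex, and suppose $c_1(E_0),\dots,c_s(E_0)$ stay
of Hodge type over $\Lambda$. Put $d=\dim\Ext^1(E_0,E_0)$ and
$r=\dim\Kern(\sigma_1,\dots,\sigma_s)$. Then the base of the miniversal
deformation of $E_0$ over $\xxx$ is set-theoretically defined by $r$ equations
in $\Spec\,\Lambda[[x_1,\dots,x_d]]$. In particular its dimension is at least
$\dim\Lambda+d-r$.
\end{intro}

This gives lifts of complexes which are not semiregular (Corollary
\ref{ramified}). There is a parallel statement for Hilbert schemes (Corollary
\ref{hilb}).

Our approach is as follows. In \S\ref{parhodge} we consider a small extension
whose kernel has trivial divided powers, and we express the images of the
obstruction under the $\sigma_i$ in terms of the crystalline Chern classes of
the \emph{deformed} complex (Proposition \ref{formula}). To avoid denominators
we pull these classes back from Grassmannians. It then remains to show that
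they depend only on $E_0$. In characteristic zero this is Poincar\'e's lemma.
In characteristic $p$ the usual substitute applies only if the whole maximal
ideal has divided powers, which already excludes $k[t]/(t^{p+1})$ and most
ramified bases. We show in \S\ref{parcurv} that the independence holds over
every quotient of a discrete valuation ring. The reason is that the relevant
divided power envelope embeds in $K[[u]]$, where a horizontal section is
determined by its initial value. In \S\ref{parmini} we deduce the theorems by
testing the miniversal deformation against discrete valuation rings.

\medskip

Let us indicate the closest earlier work. In characteristic zero, the results
of \cite{Bloch,BF} were extended to all obstructions by Pridham
\cite{Pridham} and by Bandiera, Lepri and Manetti \cite{BLM}. In
characteristic $p$, the lifting of line bundles and of morphisms along divided
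power thickenings is treated by Berthelot and Ogus \cite[\S 3]{BO2}, and our
Lemma \ref{morph} is essentially theirs. Comparing a deformed class with a
horizontal section is the idea of \cite{Bloch}. Bounding dimensions by
curvilinear obstructions goes back to Ran and Kawamata \cite{Ran,Kawamata}; see
also \cite{FM}. Divided powers were used to study the deformations of
Calabi--Yau varieties in \cite{ESB,Schroer,BT}. We know of no earlier
semiregularity theorem for complexes in positive or mixed characteristic. We
do not prove the variational conjectures for arbitrary classes, since we do
not construct semiregular representatives.

\section{Notations and preliminaries}\label{parnot}

Let $\Art$ be the category of artinian local $\Lambda$-algebras with residue
field $k$. The ring $\Lambda$ is canonically a $W$-algebra. A \emph{small
extension} is a surjection $\bar R\lra R$ in $\Art$ whose kernel $J$ is killed
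by the maximal ideal. Given one, we write $X=\xxx_R$ and
$\bar X=\xxx_{\bar R}$. Differential forms are always relative to the base
ring. A sign $\pm$ depends only on conventions and on the indices in the
formula.

\subsection{Obstruction classes}\label{parobs}

A \emph{deformation} of $E_0$ over $R\in\Art$ is a perfect complex $E$ on
$\xxx_R$ with an isomorphism $E\otimes^L_Rk\cong E_0$. We denote the set of
isomorphism classes by $\Def(R)$. For a small extension there is a class
$$o(E)\in\Ext^2_{X_0}(E_0,E_0)\otimes_kJ,$$
natural in the extension, which vanishes precisely when $E$ lifts to $\bar X$.
Moreover $\Def(k[\epsilon])=\Ext^1(E_0,E_0)$. See \cite[Theorem B]{Lowen}, in
the dual form for tensor products, or \cite[Theorem 3.1.1]{Lieblich}. Perfect
complexes glue along fibre products of surjections in $\Art$, so $\Def$ has a
hull by \cite[Theorem 2.11]{Schlessinger}. This hull is what we call the
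miniversal deformation.

Since $X$ is projective, $E$ may be represented by a bounded complex of vector
bundles $V^a$. We will need the following additivity.

\begin{lemma}\label{additive}
We have $\sigma_i(o(E))=\sum_a(-1)^a\sigma_i(o(V^a))$, where the terms on the
right use the semiregularity maps of the bundles $V^a|_{X_0}$.
\end{lemma}

\begin{proof}
Trivialize the $V^a$ on an affine cover. Choose arbitrary lifts of the
transition matrices, and local lifts of the differential. Their failure to
define a complex on $\bar X$ is a \v Cech cocycle with values in
$\mathcal{E}nd^{\cdot}(E_0)\otimes J$, and it represents $o(E)$. It has
components of internal degrees $0$, $1$ and $2$, and the first of these
represents $\bigoplus_ao(V^a)$. Similarly, the trivial local connections give a
cocycle for $\at(E_0)$ with components of internal degrees $0$ and $1$, the
first representing $\bigoplus_a\at(V^a|_{X_0})$. The trace only sees internal
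degree $0$, where it is the alternating sum of the ordinary traces.
\end{proof}

\subsection{Crystalline classes}\label{parcrys}

We use the standard properties of crystalline cohomology and its Chern classes
\cite{BO1,BI}; for finiteness and base change over non-noetherian bases we
refer to \cite{Stacks}. All divided power structures are required to be
compatible with the one on $pW$.

For $R\in\Art$ put $R_1=R/pR$. Let $\hhh^j(R)$ be the group of global sections
of the sheaf $R^jf_{\crys *}\ooo$ on the crystalline site of $\Spec(R_1)$ over
$W$, where $f:\xxx_{R_1}\lra\Spec(R_1)$ is the projection. It is a covariant
functor of $R$, and $\hhh^j(k)=H^j_{\crys}(X_0/W)$. A perfect complex $E$ on
$\xxx_R$ has Chern classes $c_i(E)\in\hhh^{2i}(R)$, compatible with base
change.

An element of $\hhh^j(R)$ can be evaluated on any divided power thickening $T$
of $R_1$, giving an element of $H^j_{\crys}(\xxx_{R_1}/T)$. If $T\lra R_1$ is a
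map in $\Art$, the latter group is $H^j_{\dR}(\xxx_T/T)$. For $T=R$ we obtain
$$\rho:\hhh^j(R)\lra H^j_{\dR}(\xxx_R/R).$$
The class $\rho(c_i(E))$ is the de Rham Chern class, so it lies in the Hodge
filtration $F^i$.

\begin{definition}\label{defhodge}
A class $\gamma\in H^{2i}_{\crys}(X_0/W)$ \emph{stays of Hodge type over
$\Lambda$} if there are compatible elements $\gamma_R\in\hhh^{2i}(R)$, for
$R\in\Art$, with $\gamma_k=\gamma$ and $\rho(\gamma_R)\in F^i$.
\end{definition}

It is enough to give the $\gamma_R$ for the rings $\Lambda/\mmm_\Lambda^n$.
Clearly the Chern classes of $E_0$ stay of Hodge type if $E_0$ extends to
$\xxx$.

\section{Obstructions and the Hodge filtration}\label{parhodge}

In this section we compute the position of a crystalline Chern class with
respect to the Hodge filtration. We treat pullbacks along morphisms in
\S\ref{parmorph}, and after a universal calculation in \S\ref{paruniv} we pass
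to complexes in \S\ref{parcompl}. Condition (\ref{MO}) is not used.

We fix a small extension $\bar R\lra R$ and divided powers on
$\aaa=J+p\bar R$ such that
\begin{equation}\label{trivial}
x^{[n]}=0\qquad\text{for }x\in J\text{ and }n\geq 2.
\end{equation}
Then $\bar R$ is a divided power thickening of $\bar R/\aaa=R_1$, whence a map
$$\bar\rho:\hhh^j(R)\lra H^j_{\dR}(\bar X/\bar R).$$
Put $\Omega^{<i}=\Omega^{\cdot}_{\bar X}/\Omega^{\geq i}_{\bar X}$. For
$y\in H^{2i}_{\dR}(\bar X/\bar R)$, let $y^{<i}$ be its image in
$H^{2i}(\bar X,\Omega^{<i})$. It vanishes if and only if $y\in F^i$. The sheaf
$J\Omega^{i-1}_{\bar X}=\Omega^{i-1}_{X_0}\otimes J$, placed in degree $i-1$,
is a subcomplex of $\Omega^{<i}$. This gives a map
$$\varepsilon:H^{i+1}(X_0,\Omega^{i-1})\otimes J\lra H^{2i}(\bar X,\Omega^{<i}).$$

\subsection{Lifting morphisms}\label{parmorph}

Let $G$ be smooth and projective over $W$. Consider a $W$-morphism
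$g:X\lra G$, with restriction $g_0$ to $X_0$. On an affine cover $(U_\alpha)$
of $\bar X$, choose lifts $g_\alpha$ of $g$. The differences
$v_{\alpha\beta}=g_\beta^*-g_\alpha^*$ are derivations, and they define the
obstruction
$$v\in H^1(X_0,g_0^*T_G)\otimes J$$
against lifting $g$. Let
$\Delta:\Omega^i_G\lra\Omega^1_G\otimes\Omega^{i-1}_G$ be the comultiplication.
For $\eta\in H^i(G,\Omega^1\otimes\Omega^{i-1})$, we define
$$v\ctr\eta\in H^{i+1}(X_0,\Omega^{i-1})\otimes J$$
by pairing the first factor with $v$ and pulling back the second factor along
$g_0$.

\begin{lemma}\label{morph}
Consider $\omega\in H^{2i}(G,\Omega^{\geq i})$, with image
$\omega_0\in H^i(G,\Omega^i)$. Its crystalline pullback
$g^*\omega\in H^{2i}_{\dR}(\bar X/\bar R)$ satisfies
$$(g^*\omega)^{<i}=\pm\varepsilon(v\ctr\Delta\omega_0).$$
\end{lemma}

\begin{proof}
Let $\iota_{\alpha\beta}:\Omega^q_G\lra J\Omega^{q-1}_{\bar X}$ be contraction
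with $v_{\alpha\beta}$ followed by pullback. Since $J^2=0$, we have
$$g_\beta^*-g_\alpha^*=d\iota_{\alpha\beta}+\iota_{\alpha\beta}d,\qquad
\iota_{\alpha\beta}+\iota_{\beta\gamma}=\iota_{\alpha\gamma}.$$
Hence $(g_\alpha^*,\iota_{\alpha\beta})$ is a cochain map from
$g^{-1}\Omega^{\cdot}_G$ to the \v Cech complex of $\Omega^{\cdot}_{\bar X}$.

We claim that it induces the crystalline pullback. Let $P^q$ be the divided
power envelope of the diagonal in $G^{q+1}$. The cosimplicial complex
$\Omega^{\cdot}_{P^q}$ resolves $\Omega^{\cdot}_G$, and the crystalline
pullback is induced by the maps
$(g_{\alpha_0},\dots,g_{\alpha_q})^*$ on it. Let $\xi,\xi',\dots$ be the
differences of local coordinates on the factors. These maps send $\xi$ and
$d\xi$ into $J\Omega^{\cdot}_{\bar X}$. By (\ref{trivial}) they therefore kill
the differential ideal generated by the products $\xi\xi'$, $\xi d\xi'$,
$d\xi d\xi'$ and the $\xi^{[n]}$ with $n\geq 2$. The quotient of
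$\Omega^{\cdot}_{P^q}$ by this ideal is an extension of $\Omega^{\cdot}_G$ by
an acyclic complex. So these quotients still resolve $\Omega^{\cdot}_G$. An
explicit map from $\Omega^{\cdot}_G$ into their total complex, inverse to the
restriction to the diagonal, is given by the identity in degree $q=0$ and by
contraction with $\sum\xi\,\partial/\partial x$ in degree $q=1$. Its
composition with the maps above is $(g_\alpha^*,\iota_{\alpha\beta})$, which
proves the claim.

On $\Omega^{\geq i}_G$, the only component of this cochain map which survives
in $\Omega^{<i}$ is
$\iota_{\alpha\beta}:\Omega^i_G\lra J\Omega^{i-1}_{\bar X}$. The formula
follows.
\end{proof}

\subsection{A universal identity}\label{paruniv}

For a vector bundle $Q$, let $h_i(Q)\in H^i(\Omega^i)$ be its Chern classes in
Hodge cohomology. We normalize the Atiyah class so that
$\tr(\at(Q))=h_1(Q)$. Put
$$\tau_j(Q)=\tr\big(\at(Q)\otimes\at(Q)^{j-1}\big)\in
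H^j(G,\Omega^1\otimes\Omega^{j-1}).$$
Thus $\tau_j$ is formed like $\tr(\at(Q)^j)$, except that the first
differential is not wedged with the others. We extend $\tau_j$ additively, and
$h=\sum_ih_i$ multiplicatively, to virtual bundles.

\begin{lemma}\label{univ}
For every virtual vector bundle $Q$ on $G$ we have
$$\Delta h_i(Q)=\sum_{j=1}^i(-1)^{j-1}\tau_j(Q)\,h_{i-j}(Q).$$
\end{lemma}

\begin{proof}
The claim is that $h^{-1}\Delta h=\sum_j(-1)^{j-1}\tau_j$. Since $\Delta$ is a
derivation, both sides are additive. So we may suppose that $Q$ is a bundle,
say of rank $n$. Then both sides are pulled back from the stack $B\GL_n$ over
$\mathbb Z$, and it suffices to prove the identity there.

The cotangent complex of $B\GL_n$ is $L=\mathfrak{gl}_n^*[-1]$, and its derived
exterior powers are $\bigwedge^qL=\Sym^q(\mathfrak{gl}_n^*)[-q]$; see
\cite{Totaro}. The identity therefore takes place in
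$$H^i\big(B\GL_n,L\otimes\textstyle\bigwedge^{i-1}L\big)=
\big(\mathfrak{gl}_n^*\otimes\Sym^{i-1}\mathfrak{gl}_n^*\big)^{\GL_n}.$$
This group is torsion free, so we may tensor with $\mathbb Q$. Newton's
identities then give
$h=\exp\big(\sum_j(-1)^{j-1}\tr(\at^j)/j\big)$, and
$\Delta\tr(\at^j)=j\tau_j$ because the trace is cyclic.
\end{proof}

\subsection{Lifting complexes}\label{parcompl}

\begin{proposition}\label{formula}
For every deformation $E$ of $E_0$ over $R$ and every $i\geq 1$, we have
$$\bar\rho(c_i(E))^{<i}=
\varepsilon\Big(\sum_{j=1}^i\pm\,\sigma_j(o(E))\,h_{i-j}(E_0)\Big).$$
\end{proposition}

\begin{proof}
Represent $E$ by a bounded complex of vector bundles $V^a$. After a twist by a
very ample line bundle, all $V^a$ are globally generated. Hence there are a
product $G$ of Grassmannians and a projective space over $W$, a morphism
$g:X\lra G$, and bundles $Q^a$ on $G$ with $V^a=g^*Q^a$. Put
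$Q=\sum_a(-1)^aQ^a$. The class $\bar\rho(c_i(E))$ is the crystalline pullback
of the de Rham Chern class of $Q$. The latter comes from
$H^{2i}(G,\Omega^{\geq i})$, with image $h_i(Q)$ in $H^i(G,\Omega^i)$. By
Lemmas \ref{morph} and \ref{univ},
$$\bar\rho(c_i(E))^{<i}=
\varepsilon\Big(\sum_{j=1}^i\pm\,(v\ctr\tau_j(Q))\,h_{i-j}(E_0)\Big).$$
It remains to identify $v\ctr\tau_j(Q)$.

Refine the cover so that $g_\alpha$ lands in an open set on which $Q^a$ is
trivialized, and let $\phi_{\alpha\beta}$ be the transition matrices. The
matrices $g_\alpha^*\phi_{\alpha\beta}$ lift the transition matrices of $V^a$.
Their failure to be a cocycle comes from
$$g_\beta^*\phi_{\beta\gamma}-g_\alpha^*\phi_{\beta\gamma}
=v_{\alpha\beta}(\phi_{\beta\gamma}).$$
Since $\at(Q^a)$ is represented by the logarithmic derivatives of the
$\phi_{\beta\gamma}$, this says that $o(V^a)$ is, up to sign, the pairing of
$v$ with $\at(Q^a)$. Also, $\at(V^a|_{X_0})$ is the pullback of $\at(Q^a)$.
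Consequently $v\ctr\tau_j(Q^a)=\pm\sigma_j(o(V^a))$, and Lemma \ref{additive}
finishes the proof.
\end{proof}

\section{Curvilinear extensions}\label{parcurv}

We call a small extension \emph{curvilinear} if it has the form
$$\bar R=O/(\pi^{n+1})\lra R=O/(\pi^n)\qquad(n\geq 1),$$
where $O$ is a complete discrete valuation ring, local over $\Lambda$, with
uniformizer $\pi$ and residue field $k$. We fix such an extension. In this
section we show that its obstructions are killed by the semiregularity maps
(Proposition \ref{vanish}).

\subsection{Divided powers}

Let $e$ be the valuation of $p$ in $O$, so that $e=\infty$ if $O$ has
characteristic $p$. Put $m=\min(n,e)$. Then $\aaa=J+p\bar R=\pi^m\bar R$ and
$R_1\cong k[u]/(u^m)$, with $u$ corresponding to $\pi$.

\begin{lemma}\label{pd}
The ideal $\aaa$ has divided powers satisfying (\ref{trivial}).
\end{lemma}

\begin{proof}
If $n<e$, then $p\bar R=0$ and $\aaa=J$ has square zero. In this case
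(\ref{trivial}) defines a divided power structure.

If $n\geq e$, then $\aaa=p\bar R$, and we use the divided powers induced by
those on $pO$. Here $O$ has characteristic zero, so $p>2$ by (\ref{prime}).
For $x\in\pi^nO$ and $j\geq 2$, the valuation of $x^j/j!$ is at least
$$jn-\frac{e(j-1)}{p-1}=n+(j-1)\Big(n-\frac{e}{p-1}\Big)>n.\qedhere$$
\end{proof}

So the results of \S\ref{parhodge} apply to our extension.

\subsection{Rigidity}\label{parrigid}

Let $D$ be the $p$-adically completed divided power envelope of $(p,u^m)$ in
$W[u]$. Explicitly, $D$ is the completion of the free $W$-module with basis
$u^a/\lfloor a/m\rfloor!$, for $a\geq 0$. It is a local ring with residue field
$k$, and
\begin{equation}\label{embed}
D\subset K[[u]].
\end{equation}
There are divided power morphisms $D\lra\bar R:u\longmapsto\pi$ and
$D\lra W:u\longmapsto 0$. The complex
$$C=R\Gamma_{\crys}(\xxx_{R_1}/D)$$
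is perfect over $D$, and its formation commutes with base change. In
particular, its base changes to $\bar R$, $W$ and $k$ compute
$H^{\cdot}_{\dR}(\bar X/\bar R)$, $H^{\cdot}_{\crys}(X_0/W)$ and
$H^{\cdot}_{\dR}(X_0/k)$.

Consider also the two divided power morphisms $D\lra D[\eta]/(\eta^2)$ given
by $u\longmapsto u$ and $u\longmapsto u+\eta$. The corresponding base changes
of $C$ are canonically isomorphic. This isomorphism induces the Gauss--Manin
connection on the cohomology of $C\otimes_DK[[u]]$.

\begin{lemma}\label{free}
\begin{enumerate}
\item Each $H^j(C)$ is a free $D$-module of rank $b_j$.
\item The Hodge--de Rham spectral sequence of $\bar X/\bar R$ degenerates. Its
terms are free over $\bar R$ and commute with base change.
\item The map $\varepsilon$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Represent $C$ by a minimal complex of finite free $D$-modules. Its term in
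degree $j$ has rank $\dim H^j_{\dR}(X_0/k)$, which is $b_j$ by (\ref{MO}). A
finitely generated $K[[u]]$-module with a connection is free. So the cohomology
modules of $C\otimes_DK[[u]]$ are free, and by putting $u=0$ we see that their
ranks are again the $b_j$. Hence the differential of the minimal complex
vanishes over $K[[u]]$. By (\ref{embed}) it vanishes over $D$.

(2) Write $\ell$ for length. By (1) and (\ref{MO}),
$$b_j\,\ell(\bar R)=\ell\big(H^j_{\dR}(\bar X/\bar R)\big)\leq
\sum_{a+b=j}\ell\big(H^b(\bar X,\Omega^a)\big)\leq
\sum_{a+b=j}\ell(\bar R)\dim H^b(X_0,\Omega^a)=b_j\,\ell(\bar R).$$
So both inequalities are equalities. The first equality gives the
degeneration. The second shows that a minimal free complex representing
$R\Gamma(\bar X,\Omega^a)$ has zero differential.

(3) The map $\varepsilon$ is the composition
$$H^{i+1}(X_0,\Omega^{i-1})\otimes J\lra H^{i+1}(\bar X,\Omega^{i-1})\lra
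H^{2i}(\bar X,\Omega^{<i}).$$
The first map is injective by freeness, and the second by degeneration.
\end{proof}

The next statement is our substitute for Poincar\'e's lemma.

\begin{proposition}\label{rigid}
If $\gamma\in\hhh^j(R)$ has image zero in $\hhh^j(k)$, then
$\bar\rho(\gamma)=0$.
\end{proposition}

\begin{proof}
Evaluating $\gamma$ on the thickenings $D/p^\nu D$ gives an element $y$ of the
free module $H^j(C)$. Since $\gamma$ is a section on the crystalline site, the
values obtained from $y$ by any base change of thickenings are again values of
$\gamma$. This has three consequences: $y$ is horizontal, its image under
$D\lra W$ is zero, and its image under $D\lra\bar R$ is $\bar\rho(\gamma)$.

Choose a basis of $H^j(C)$ and use (\ref{embed}) to view $y$ as a vector of
power series over $K$. Then $y(0)=0$ and $y'+Ay=0$ for some matrix $A$ over
$K[[u]]$. If $y$ had order $a\geq 1$, then $y'$ would have order $a-1$, while
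$Ay$ has order at least $a$. Hence $y=0$.
\end{proof}

\subsection{Vanishing of obstructions}

\begin{proposition}\label{vanish}
Suppose $c_1(E_0),\dots,c_s(E_0)$ stay of Hodge type over $\Lambda$. For every
curvilinear extension $\bar R\lra R$ and every deformation $E$ of $E_0$ over
$R$, we have
$$\sigma_i(o(E))=0\qquad(1\leq i\leq s).$$
\end{proposition}

\begin{proof}
Fix $i\leq s$, and let $(\gamma_R)$ extend $c_i(E_0)$ as in Definition
\ref{defhodge}. The difference $c_i(E)-\gamma_R$ has image zero in
$\hhh^{2i}(k)$. Moreover $\gamma_R$ is the image of $\gamma_{\bar R}$, and the
identity $(\bar R,p\bar R)\lra(\bar R,\aaa)$ is a divided power morphism. So
Proposition \ref{rigid} gives
$$\bar\rho(c_i(E))=\bar\rho(\gamma_R)=\rho(\gamma_{\bar R})\in F^i.$$
By Proposition \ref{formula} and Lemma \ref{free}(3), it follows that
$$\sum_{j=1}^i\pm\,\sigma_j(o(E))\,h_{i-j}(E_0)=0.$$
Since $h_0=1$, the result follows by induction on $i$.
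\end{proof}

\section{Miniversal deformations}\label{parmini}

In \S\ref{pareq} we turn Proposition \ref{vanish} into a statement on hulls,
which contains Theorems \ref{A} and \ref{C}. Theorem \ref{B} and the
applications are derived in \S\ref{parspecial} and \S\ref{parfurther}.

\subsection{The number of equations}\label{pareq}

In order to treat subschemes along with complexes, we consider the following
data:
\begin{itemize}
\item A functor $\mathcal F$ on $\Art$ with a hull $P/I$. Here
$P=\Lambda[[x_1,\dots,x_d]]$ and $d=\dim\mathcal F(k[\epsilon])$. We write
$\nnn$ for the maximal ideal of $P$, so that $I\subset\mmm_\Lambda P+\nnn^2$.
\item An obstruction theory for $\mathcal F$ in a finite dimensional vector
space $V$. That is, to every small extension and every element of
$\mathcal F(R)$ is assigned a class in $V\otimes J$, natural in the extension,
which vanishes precisely when the element lifts.
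\item A natural transformation $\mathcal F\lra\Def$, and a linear map
$\lambda:V\lra\Ext^2(E_0,E_0)$ taking obstructions to obstructions.
\end{itemize}

The following lemma is standard.

\begin{lemma}\label{equations}
Let $e_1,\dots,e_N$ be a basis of $V$. Then $I$ has generators $f_1,\dots,f_N$
with the following property. Let $\psi:P\lra O$ be a local homomorphism to a
discrete valuation ring as in \S\ref{parcurv}, with $\psi(I)O=(\pi^n)$. Then
the obstruction against lifting the induced element of
$\mathcal F(O/(\pi^n))$ to $O/(\pi^{n+1})$ is $\sum_ae_a\otimes\psi(f_a)$.
\end{lemma}

\begin{proof}
For $M\gg 0$ we have $I\cap\nnn^M\subset\nnn I$, by the Artin--Rees lemma. Then
$$P/(\nnn I+\nnn^M)\lra P/(I+\nnn^M)$$
is a small extension with kernel $I/\nnn I$. By naturality, the obstruction of
the miniversal element is independent of $M$. Write it as
$\sum_ae_a\otimes f_a$ with $f_a\in I$. The stated property follows from
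naturality, taking $M>n$.

Put $I_1=(f_1,\dots,f_N)+\nnn I$. The miniversal element lifts to
$P/(I_1+\nnn^M)$. By versality, the projection $P/I\lra P/(I+\nnn^M)$ lifts to
a map $P/I\lra P/(I_1+\nnn^M)$. This map is surjective, since
$I\subset\mmm_\Lambda P+\nnn^2$, and it kills $\nnn^M$. Comparing lengths gives
$I_1+\nnn^M=I+\nnn^M$, whence $I_1=I$. By Nakayama's lemma the $f_a$ generate
$I$.
\end{proof}

\begin{theorem}\label{general}
Suppose $c_1(E_0),\dots,c_s(E_0)$ stay of Hodge type over $\Lambda$, and let
$r$ be the dimension of the kernel of
$(\sigma_1\lambda,\dots,\sigma_s\lambda)$ on $V$.
\begin{enumerate}
\item There are $f_1,\dots,f_r\in I$ with
$\sqrt I=\sqrt{(f_1,\dots,f_r)}$. In particular, every irreducible component
of $\Spec(P/I)$ has dimension at least $\dim\Lambda+d-r$.
\item If $r=0$, then $I=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose the basis in Lemma \ref{equations} so that $e_1,\dots,e_r$ span the
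kernel, and put $I'=(f_1,\dots,f_r)$. Suppose $\sqrt{I'}\neq\sqrt I$. The
punctured spectrum of a noetherian local ring is Jacobson. So there is a prime
$\mathfrak p$ with $\dim P/\mathfrak p=1$ which contains $I'$ but not $I$. The
normalization $O$ of $P/\mathfrak p$ is a complete discrete valuation ring with
residue field $k$. Let $\psi:P\lra O$ be the natural map. Then
$\psi(I)O=(\pi^n)$ for some $n\geq 1$.

For the curvilinear extension $O/(\pi^{n+1})\lra O/(\pi^n)$, the obstruction
of the induced element is
$$\sum_{a>r}e_a\otimes\psi(f_a)\in V\otimes(\pi^n)/(\pi^{n+1}).$$
It is nonzero, because the $\psi(f_a)$ generate $(\pi^n)$. By the choice of
basis, it is therefore not killed by
$(\sigma_1\lambda,\dots,\sigma_s\lambda)$. This contradicts Proposition
\ref{vanish}, and proves the first claim of (1). The bound on dimensions is
Krull's theorem. Part (2) follows since $P$ is reduced.
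\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{C}]
Theorem \ref{C} is Theorem \ref{general}(1) for $\mathcal F=\Def$ and
$\lambda=1$. In Theorem \ref{A}, the implication $(1)\Rightarrow(3)$ is Theorem
\ref{general}(2), and $(2)\Rightarrow(1)$ was noted after Definition
\ref{defhodge}. If (3) holds, then putting all $x_a=0$ gives a compatible
system of deformations over the rings $\Lambda/\mmm_\Lambda^n$. By
Grothendieck's existence theorem for perfect complexes
\cite[Proposition 3.6.1]{Lieblich}, it comes from a perfect complex on $\xxx$.
\end{proof}

\subsection{The three basic cases}\label{parspecial}

\begin{proof}[Proof of Theorem \ref{B}]
The conditions in (2) and (3) are clearly necessary. In each case we verify
condition (1) of Theorem \ref{A}.

(1) Here $E_0$ is itself a complex on $\xxx=X_0$.

(2) For all $n$ we have
$\hhh^j(W/p^n)=H^j_{\crys}(X_0/W)=H^j_{\dR}(\xxx/W)$. So $c_i(E_0)$ stays of
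Hodge type if and only if it lies in $F^iH^{2i}_{\dR}(\xxx/W)$. Applying Lemma
\ref{free}(2) with $O=W$ and passing to the limit, we see that
$H^{2i}_{\dR}(\xxx/W)/F^i$ is torsion free. So the condition may be checked
over $K$. There it is equivalent to the condition on the Chern character,
because the Hodge filtration is multiplicative.

(3) Apply Lemma \ref{free} with $O=k[[t]]$. Since $W[[t]]\subset D$, its proof
shows that $M=H^{2i}_{\crys}(\xxx/W[[t]])$ is free and commutes with base
change. By passage to the limit, the Hodge cohomology of $\xxx$ is free and the
Hodge--de Rham spectral sequence degenerates. A horizontal $\gamma\in M$
extending $c_i(E_0)$ defines compatible elements of
$\hhh^{2i}(k[t]/(t^n))$. It remains to show that $\gamma$ modulo $p$ lies in
$F^i$.

Let $\varphi$ be the Frobenius on $M$ for the lift $t\longmapsto t^p$. The
elements $\varphi(\gamma)$ and $p^i\gamma$ are horizontal and agree at $t=0$.
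As in the proof of Proposition \ref{rigid}, they are equal. We now use Mazur's
theorem in the form \cite[Theorem 8.26]{BO1}. Under the freeness and
degeneration just verified, it says that an element of the Frobenius pullback
of $M$ whose image under $\varphi$ is divisible by $p^i$ reduces modulo $p$ to
an element of the Frobenius pullback of $F^i$. Since Frobenius is faithfully
flat on $k[[t]]$, we conclude that $\gamma$ modulo $p$ lies in $F^i$.
\end{proof}

\subsection{Further consequences}\label{parfurther}

Semiregularity can be replaced by a condition on dimensions, at the cost of a
finite extension of the base.

\begin{corollary}\label{ramified}
In Theorem \ref{C}, suppose that $\Lambda$ is a discrete valuation ring, and
that the miniversal deformation of $E_0$ on the fixed variety $X_0$ has
dimension at most $d-r$. Then $E_0$ extends to $\xxx_{\Lambda'}$ for a finite
extension $\Lambda\subset\Lambda'$ of discrete valuation rings.
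\end{corollary}

\begin{proof}
The hull has dimension at least $d-r+1$, and its closed fibre has dimension at
most $d-r$. So it has a one-dimensional quotient domain in which the
uniformizer of $\Lambda$ is nonzero. Take for $\Lambda'$ the normalization of
this quotient, and algebraize as before.
\end{proof}

\begin{remark}
Let $\xxx$ be the canonical lift of an ordinary abelian variety, with $p>2$.
Then $F^i$ is the part of crystalline cohomology of slope at least $i$. So it
contains the $i$-th Chern class of every complex. Thus every semiregular
complex lifts to $\xxx$, and Theorem \ref{C} applies to every complex and
every $s$.
\end{remark}

Next consider a local complete intersection $Z_0\subset X_0$ of pure
codimension $c$, with ideal $\mathcal I$ and normal bundle $\mathcal N$. We
define its semiregularity map as the composition
$$\sigma_{Z_0}:H^1(Z_0,\mathcal N)\subset\Ext^1(\mathcal I,\ooo_{Z_0})\lra
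\Ext^2(\ooo_{Z_0},\ooo_{Z_0})\overset{\sigma_c}{\lra}H^{c+1}(X_0,\Omega^{c-1}).$$
In characteristic zero this is Bloch's map, up to a nonzero constant
\cite[\S 8]{BF}.

\begin{corollary}\label{hilb}
Suppose the crystalline class of $Z_0$ stays of Hodge type over $\Lambda$. Then
the Hilbert scheme of $\xxx/\Lambda$ has dimension at least
$$\dim\Lambda+h^0(\mathcal N)-\dim\Kern(\sigma_{Z_0})$$
at $Z_0$. If $\sigma_{Z_0}$ is injective, then the Hilbert scheme is smooth
over $\Lambda$ at $Z_0$, and $Z_0$ extends to a flat closed subscheme of
$\xxx$.
\end{corollary}

\begin{proof}
The local Hilbert functor has tangent space $H^0(\mathcal N)$ and an
obstruction theory in $H^1(\mathcal N)$. The map $Z\longmapsto\ooo_Z$ is
compatible with obstructions \cite[IV.3.2]{Illusie}. The cohomology of $X_0$ is
torsion free, so Riemann--Roch gives $c_i(\ooo_{Z_0})=0$ for $0<i<c$ and
$c_c(\ooo_{Z_0})=(-1)^{c-1}(c-1)!\,[Z_0]$. Now apply Theorem \ref{general} with
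$s=c$.
\end{proof}

\begin{remark}
Line bundles are always semiregular, and they show that two of our hypotheses
are needed. Without (\ref{MO}) the Picard scheme may be non-reduced
\cite{Igusa}, so that Theorem \ref{B}(1) fails. Over a ramified base,
Definition \ref{defhodge} cannot be replaced by its rational version. Indeed,
take the lift $A$ of an ordinary elliptic curve $A_0$ whose Serre--Tate
parameter is a primitive $p$-th root of unity. There is an endomorphism $\phi$
of $A_0$ such that $p\phi$ lifts to $A$ and $\phi$ does not. It defines a line
bundle on $A_0\times A_0$ which does not lift to $A\times A$, although its
$p$-th power does.
\end{remark}

\end{document}
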